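# Parametric shortest paths and minimum ratio cycles in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chakraborty, Fischer, Lachish and Yuster showed that a digraph whose edge weights are linear functions of a parameter can be preprocessed in $\tilde O(n^4)$ time so that, for any parameter value, single-source shortest paths take $O(m+n\log n)$ time. We reduce the preprocessing time to $O(m^{1+\varepsilon})$, for every fixed $\varepsilon>0$ and arbitrary real coefficients, using randomization. The same method gives strongly polynomial $O(m^{1+\varepsilon})$-time algorithms for the minimum cost-to-time ratio cycle and the minimum mean cycle.

## 1. Introduction

Let $G$ be a digraph with $n$ vertices, $m$ edges and no isolated vertices. Edge $e$ has weight $w_e(\lambda)=b_e+\lambda a_e$, where $a_e,b_e$ are reals of either sign. The set
$$F=\{\lambda : w(\lambda)\text{ has no negative cycle}\}$$
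is a closed interval, possibly empty or unbounded.

The first main theorem of Chakraborty, Fischer, Lachish and Yuster [1] computes $F$, and vertex potentials valid throughout $F$, in $\tilde O(n^4)$ time. Each instantiation of $\lambda$ then needs only Dijkstra's algorithm. They ask whether the preprocessing time can be improved.

### Previous results

The bottleneck is computing $F$. This contains the minimum cost-to-time ratio cycle problem (all $a_e<0$) and the minimum mean cycle problem (all $a_e=-1$). The following bounds are independent of the sizes of the numbers.

| Problem | Time | Source |
|---|---|---|
| General preprocessing | $\tilde O(n^4)$ | [1] |
| Minimum ratio cycle | $\tilde O(n^3)$ | Megiddo [2] |
| Minimum ratio cycle | $\tilde O(m^{3/4}n^{3/2})$ or $n^3/2^{\Omega(\sqrt{\log n})}$ | Bringmann, Hansen, Krinninger [3] |
| Minimum mean cycle | $O(mn)$ | Karp [4] |
| Shortest paths for one given $\lambda$ | $m^{1+o(1)}$ | Hair, Li, Li, Zhang [5] |

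Karczmarz, Nadara and Sokołowski [6] list the bounds of [3] as the best known. The later result [5] speeds up parametric search, but a polynomial overhead remains, because parametric search tests a value of $\lambda$ in every round of a parallel shortest path algorithm. For example, the work–depth tradeoff of [7], even if extended to negative weights, would give about $nm^{2/3}$. For integer data, bisection is fast, but its time depends on the bit length.

### New results

**Theorem 1.** For every fixed $\varepsilon>0$ there is a randomized $O(m^{1+\varepsilon})$-time algorithm that, with high probability, computes $F$ exactly, together with advice consisting of $O(n)$ numbers. Given any $\lambda$, the advice decides in $O(1)$ time whether $w(\lambda)$ has a negative cycle. If there is none, shortest paths from any source can be computed deterministically in $O(m+n\log n)$ time.

**Theorem 2.** Let the edges of a digraph have real costs and real transit times, with every directed cycle having positive total time. For every fixed $\varepsilon>0$, a cycle of minimum cost-to-time ratio can be found with high probability by a strongly polynomial algorithm using $O(m^{1+\varepsilon})$ operations. In particular, this holds for the minimum mean cycle.

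Both bounds are optimal up to the factor $m^\varepsilon$. We do not address the other two theorems of [1], which concern distance oracles.

### Method and credit

We do not use parametric search. Each edge carries a positive slack that performs a random walk, and an edge is deleted when its slack becomes large. The sum of the logarithms of the slacks drifts upward, while the total slack on an optimal cycle stays small. The steps come from a dynamic, well-conditioned decomposition of the edge costs, which we call a *frame*.

The progress measure is inspired by the dual $\ell_1$ interior point method of van den Brand et al. [8]. Sampling one coordinate per step follows Grigoriadis and Khachiyan [9], and eliminating variables follows the tradition of Tardos [10]. Section 4 and the recursion in Section 6 adapt the expander hierarchy of [11] and its capacitated version in [8]. The new ingredients are the elimination process (Section 3) and the treatment of real costs at an unknown parameter value (Section 5).

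## 2. Conventions and cited results

We use a real RAM with $+,-,\times,\div$, comparisons and random bits. We round only polynomially bounded numbers, by binary search. Random choices are simulated with negligible error using $O(\log m)$ bits each. Loops in the input are subdivided.

Fix a large integer $D$, assume $m$ is sufficiently large, and put
$$\phi=1/\lceil m^{1/D^2}\rceil,\qquad \Gamma=\phi^{-4}.$$
Thus $\Gamma$ exceeds every quantity of the form $\phi^{-3}m^{o(1)}$. Hidden constants may depend on $D$, except in exponents written $O(1/D)$. We write poly for $m^{O(1)}$. "With high probability" (w.h.p.) means probability at least $1-m^{-C}$ for any desired constant $C$.

Graphs may have parallel edges. Edges are oriented, but cuts, connectivity, walks and spanning trees ignore the orientation. For a vertex function $z$ and an edge $e$ from $v$ to $v'$, let $(\nabla z)_e=z(v')-z(v)$. Vectors of the form $\nabla z$ are *tensions*, and $x\equiv x'$ means that $x-x'$ is a tension. For a set $S$ we write $x(S)=\sum_{s\in S}x_s$.

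We use three known results.

**(A) Expander decomposition** ([12], Theorem 1.4 and the derandomization stated after it). Let an unweighted multigraph undergo $O(L)$ edge deletions, loop insertions and vertex splits, with at most $L$ edges ever created. A split distributes the edge ends at a vertex between two vertices, so a loop may become an edge joining them. For any $\psi\in(0,1)$, one can deterministically maintain a vertex partition in total time $L^{1+o(1)}/\psi^2$ such that:

- the partition is only ever refined;
- it cuts at most $\psi L$ edges;
- each part induces a graph of conductance at least $\psi/L^{o(1)}$, with loops counted in volumes.

This form follows by rescaling the parameter and padding with loops on a dummy vertex.

**(B) Integer min-cost flow.** Consider an $L$-edge digraph with polynomially bounded integer capacities and costs, the costs being of either sign. Given a threshold, one can maintain under edge deletions whether some circulation has cost at most that threshold, deterministically and in total time $L^{1+o(1)}$ ([8], Theorem 1.6). An optimal circulation and optimal dual potentials can be computed in $L^{1+o(1)}$ time [13, 8].

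**(C) Real-weight shortest paths** ([5], Theorem 1.1). There is a Las Vegas algorithm for single-source shortest paths with real weights that takes $m^{1+o(1)}$ time w.h.p. By imposing a time limit and checking the output, we can w.h.p. either find $z$ with $w+\nabla z\ge0$ or correctly report that $w$ has a negative cycle.

## 3. Frames and the elimination process

A *network* is a loopless graph in which each edge has a capacity $u_e\in[1/\mathrm{poly},\mathrm{poly}]$, a cost vector $c_e\in\mathbb R^2$, and a real number $f_e$ called its flow. Flow conservation is not required. For $p\in\mathbb R^2$ put
$$c^p_e=\langle c_e,p\rangle,\qquad \|x\|_G=\sum_{e\in G}u_e|x_e|,\qquad N_G(p)=\min_{x\equiv c^p}\|x\|_G .$$
The superscript $p$ has the same meaning for other $\mathbb R^2$-valued objects. An *edge update* inserts or deletes an edge. A *flow update* changes one $f_e$.

A **frame** is a finite family of *atoms*. Atom $i$ has an implicit vector $A_i\in\mathbb R^E$ and stores a weight $u_i>0$ and the number $f_i=\langle f,A_i\rangle$. It is either a *cut atom* or a *cost atom*. A cost atom also stores a vector $c_i\in\mathbb R^2$. We require:

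- **(F1)** For every cut atom, $A_i$ is a tension.
- **(F2)** For every $p$, we have $\sum_{i\text{ cost}}c_i^pA_i\equiv c^p$.
- **(F3)** Each atom has a sampler returning a random vector $\sigma\in\{0\}\cup\{\pm\mathbf 1_e:e\in E\}$ with $\mathbb E\sigma_e=u_eA_i(e)/u_i$ for all $e$.

The frame has **quality $\gamma$ at $p$** if every $r\equiv c^p$ can be written as
$$r=\sum_i\xi_iA_i,\qquad\text{with }\ \xi_i=c_i^p\ \text{ for cost atoms and }\ \sum_i u_i|\xi_i|\le\gamma\|r\|_G. \tag{1}$$

**Proposition 3.** There is an integer $\gamma=m^{O(1/D)}$ with the following property. Let an initially empty network with at most $m$ edges undergo $R$ edge updates, where $m\le R\le\mathrm{poly}$. A frame can be maintained in total time $R\,m^{O(1/D)}$, with samplers taking polylogarithmic time. For each fixed $p$, unknown to the algorithm, w.h.p. the frame has quality $\gamma$ at $p$ after every update. The updates may be chosen adaptively.

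Sections 4–6 prove this. We first show how to use it.

**Proposition 4.** Suppose $F$ is nonempty and bounded above, and let $\beta=\max F$. In time $m^{1+O(1/D)}$, with probability at least $3/4$, we can compute $\beta$ and a subgraph that contains a directed cycle and in which every directed cycle has weight zero at $\beta$.

*Proof.* There are finitely many simple directed cycles, so one of them, $C^*$, has weight zero at $\beta$ and $a(C^*)<0$. Put $c_e=(b_e,a_e)$ and $p^*=(1,\beta)$.

Let $\eta=1/(2\gamma)$, and let $J$ be the least integer with $(1+\eta)^J\ge m^3$. Each edge has a counter $j_e$, initially $0$, and a slack $s_e=(1+\eta)^{j_e}$. Maintain a frame for the undeleted edges with $u_e=f_e=1/s_e$. Define
$$\Psi(p)=\sum_{i\text{ cost}}\bigl(f_i\,c_i^p-u_i|c_i^p|/\gamma\bigr).$$
Run at most $R=10mJ/\eta$ rounds of the following procedure. For large $D$ we have $R=O(m\gamma^2\log m)\le m^2$.

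1. If a cut atom $i$ has $|f_i|\ge u_i/\gamma$, set $\xi_i=\operatorname{sign}f_i$, set all other coefficients to zero, and go to step 4.
2. If $\Psi(0,1)\ge0$, take $p=(0,1)$. Otherwise $\Psi(1,\lambda)\to-\infty$ as $\lambda\to\infty$. In that case take $p=(1,\lambda)$ for the largest $\lambda$ with $\Psi(1,\lambda)\ge0$, and fail if there is none.
3. Set $\xi_i=c_i^p$ on cost atoms and $\xi_i=0$ on cut atoms. If $\xi=0$, halt: output $\lambda$ and the current graph if $p=(1,\lambda)$, and fail otherwise.
4. Let $Z=\sum_i u_i|\xi_i|$. Choose atom $i$ with probability $u_i|\xi_i|/Z$. Run its sampler and multiply the result by $\operatorname{sign}\xi_i$ to obtain $\sigma$.
5. If $\sigma=-\mathbf 1_e$, replace $j_e$ by $\max(j_e-1,0)$. If $\sigma=\mathbf 1_e$, increase $j_e$ by one with probability $1/(1+\eta)$. Delete $e$ if $j_e$ reaches $J$.

Call a round *good* if, at its start and at the start of all earlier rounds, $C^*$ is intact and the frame has quality $\gamma$ at $p^*$.

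**The direction of a good round.** Since $\beta\in F$, there is $r\equiv c^{p^*}$ with $r\ge0$. As $f=u$, we have $\langle f,r\rangle=\|r\|$. The coefficients $\xi^*$ given by (1) therefore satisfy
$$\sum_i\bigl(f_i\xi_i^*-u_i|\xi_i^*|/\gamma\bigr)\ge0 .$$
If step 2 is reached, all terms belonging to cut atoms are nonpositive, so $\Psi(p^*)\ge0$. Hence step 2 does not fail, and it chooses either $p=(0,1)$ or some $\lambda\ge\beta$. In both cases $c^p(C^*)\le0$, with equality only for $p=p^*$.

If step 3 halts, then $c^p$ is a tension on the current graph by (F2). Thus $c^p(C^*)=0$, so $p=p^*$ and the output is correct.

Otherwise the round reaches step 4. Put $x=\sum_i\xi_iA_i$. Whether $\xi$ came from step 1 or step 3, (F1)–(F3) give
$$x(C^*)\le0,\qquad \mathbb E\sigma_e=\frac{x_e}{s_eZ},\qquad \mathbb E\sum_e\sigma_e=\frac{\sum_i f_i\xi_i}{Z}\ge\frac1\gamma . \tag{2}$$

**Progress.** By (2), such a round increases $\sum_ej_e$ by at least $1/\gamma-\eta=\eta$ in conditional expectation. Counting deleted edges at value $J$, this sum never exceeds $mJ$. So the expected number of good rounds reaching step 4 is at most $mJ/\eta$. The probability that there are $R$ of them is at most $1/10$.

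**Survival of $C^*$.** The outcome $\sigma=\pm\mathbf 1_e$ changes $s_e$ by $\pm\eta s_e/(1+\eta)$ in expectation. The only exception is a suppressed decrease at $s_e=1$, which makes a difference of less than $1$. By (2), the expected change of $s(C^*)$ in a good round is at most
$$\frac{\eta}{1+\eta}\cdot\frac{x(C^*)}{Z}+1\le1 .$$
After the last good round, therefore, $\mathbb E\,s(C^*)\le m+R$. Deleting an edge of $C^*$ requires $s(C^*)\ge m^3$. By Markov's inequality, the probability that a good round does so is at most $(m+R)/m^3=o(1)$.

The quality guarantee also fails with probability $o(1)$. So the algorithm succeeds with probability at least $9/10-o(1)$.

**Time.** A round causes at most two edge updates. Keep the cut atoms in a heap ordered by $|f_i|/u_i$.

The function $\Psi(1,\cdot)$ is concave and piecewise linear, with breakpoints $-c_{i1}/c_{i2}$. Store these in a balanced search tree with subtree sums of $u_i\operatorname{sign}(c_{i2})c_i$. Store the atoms with $c_{i2}=0$ in a second tree, weighted by $u_i|c_{i1}|$, and maintain $\sum_i f_ic_i$. Values and one-sided derivatives of $\Psi(1,\cdot)$, its largest root, and the sample in step 4 are then available in polylogarithmic time. The total time is $R\,m^{O(1/D)}=m^{1+O(1/D)}$. ∎

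## 4. A decremental hierarchy of cuts

In Sections 4 and 5, graphs are loopless and have at most $M$ edges and $2M$ vertices, where $m^{\Omega(1)}\le M\le\mathrm{poly}$.

A partition is *refining* if it changes only by splitting parts. We process splits as a sequence of binary splits, relabelling the side with fewer vertices and scanning its edges. This takes $\tilde O(M)$ total time per partition. Let $\deg_{\mathcal P}(v)$ be the total capacity of the present edges at $v$ that are cut by $\mathcal P$. An edge is *ever cut* if it is cut at some time while it is present.

**Lemma 5.** There is an integer $\chi=m^{o(1)}$ with the following property. Let $H$ undergo edge deletions. Let $\mathcal P$ be a refining partition whose ever-cut edges have total capacity at most $W$. Let $t\ge0$ be vertex weights, each raised at most once, with total at most $W$. In total time $M\phi^{-3}m^{o(1)}$ we can maintain a refining partition $\mathcal Q$, coarser than $\mathcal P$, such that:

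**(a)** The edges ever cut by $\mathcal Q$ have total capacity at most $\phi W$.

**(b)** Put $\nu=\phi(\deg_{\mathcal P}+t)+\deg_{\mathcal Q}$. Each $X\in\mathcal Q$ induces a graph that is connected after contracting the parts of $\mathcal P$. For every union $Y\subseteq X$ of such parts,
$$u\bigl(E(Y,X\setminus Y)\bigr)\ge\min\{\nu(Y),\nu(X\setminus Y)\}/\chi .$$

*Proof.* Let $\omega=\phi W/(2M)$. Define $\bar\nu\ge\nu$ like $\nu$, but counting all edges cut so far, including those since deleted. Maintain an auxiliary multigraph whose vertices are the parts of $\mathcal P$. It contains:

- $\lfloor u_e/\omega\rfloor$ copies of each edge $e$ cut by $\mathcal P$;
- for each vertex $v$ of $H$, $1+\lfloor\bar\nu(v)/(\phi\omega)\rfloor$ loops at the part containing $v$.

When a part splits, insert the copies of the newly cut edges as loops, and then split the auxiliary vertex. When an edge of $H$ is deleted, delete its copies unless $\mathcal Q$ already cuts it. Obtain $\mathcal Q$ from (A) with $L=14M/\phi$ and $\psi=\phi/14$, inserting further loops whenever $\bar\nu$ grows.

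As long as (a) holds, $\bar\nu(V)\le5\phi W$. The number of auxiliary edges requested so far is then at most
$$W/\omega+2M+5W/\omega\le L.$$
As long as this budget is respected, (A) cuts at most $M$ copies. Each edge has capacity at most $\omega$ times one plus its number of copies. So the edges ever cut by $\mathcal Q$ have total capacity at most $2M\omega=\phi W$. Induction over the auxiliary updates proves both the budget and (a).

Every auxiliary vertex has a loop, so positive conductance implies connectivity. A set $Y$ has auxiliary volume at least $\nu(Y)/(\phi\omega)$, and each copy accounts for capacity $\omega$. The conductance bound $\phi/m^{o(1)}$ now gives (b). ∎

Now let $H$ be a network undergoing edge deletions, scaled so that its capacities lie in $[1,\mathrm{poly}]$. Over time, at most $\tau\le\mathrm{poly}$ of its vertices are permanently declared *terminals*.

Let $W_0$ be the initial total capacity and $W_j=\phi^jW_0$. Let $h=O(1)$ be the least index with $W_h<1$. Let $t_j$ equal $W_j/\tau$ on terminals and zero elsewhere. Start with the singleton partition $\mathcal P_0$, and obtain $\mathcal P_{j+1}$ by applying Lemma 5 to $\mathcal P_j,W_j,t_j$. Then $\mathcal P_h$ cuts no edge.

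The parts at levels $0,\dots,h$ are the nodes of a rooted forest whose leaves are the vertices. For a non-root node $S$ at level $j$, write $S^+$ for its parent and put
$$\mu_j=\deg_{\mathcal P_j}+t_j,\qquad \mu(S)=\mu_j(S).$$
Thus $\mu(S)$ is at least the capacity of the boundary of $S$. Call a node *marked* if it contains a terminal.

**Lemma 6.**

**(a)** Every vertex function $z$ extends to the nodes of the forest so that
$$\sum_{S\text{ non-root}}\mu(S)\,|z(S)-z(S^+)|\le\phi^{-1}m^{o(1)}\|\nabla z\|_H .$$

**(b)** The forest of marked nodes, with a capacity $u_S\in[\mu(S),4\mu(S)]$ on each edge $S^+S$, can be maintained using $O(\tau\log m)$ edge updates in total.

*Proof.* (a) The measure $\nu_j=\phi\mu_j+\deg_{\mathcal P_{j+1}}$ from Lemma 5 dominates both $\phi\mu_j$ and $\mu_{j+1}$. Working upward, give each node at level $j+1$ a $\nu_j$-weighted median of its children's values. Let $S_j(v)$ be the level-$j$ node containing $v$, and set
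$$E_j=\sum_v\mu_j(v)\,|z(v)-z(S_j(v))|,\qquad T_j=\sum_{S\in\mathcal P_j}\nu_j(S)\,|z(S)-z(S^+)| .$$
Integrate Lemma 5(b) over the threshold cuts on either side of each median. This gives
$$T_j\le\chi\sum_{e=vv'\text{ cut by }\mathcal P_j}u_e\,|z(S_j(v))-z(S_j(v'))|\le\chi\bigl(\|\nabla z\|_H+E_j\bigr).$$
Also $E_0=0$, and $E_{j+1}\le E_j+T_j$ because $\mu_{j+1}\le\min(\mu_j,\nu_j)$. Hence $\sum_jT_j\le(1+\chi)^h\|\nabla z\|_H$. Since $\mu_j\le\nu_j/\phi$, the claim follows.

(b) When a marked node splits, the side with more terminals keeps its identity. If the other side is marked, create a node for it and reattach its marked children. At most $\tau$ marked nodes are created per level. Each split reattaches at most as many children as the smaller side has terminals, for a total of $O(\tau\log m)$.

Set $u_S=2\mu(S)$ when a marked node is created, and reset it to this value whenever it leaves $[\mu(S),4\mu(S)]$. At level $j$, marked nodes satisfy $W_j/\tau\le\mu(S)\le3W_j$. So an upward reset requires $\mu(S)$ to grow by at least $W_j/\tau$. Growth comes only from newly cut edges and new terminals, and totals at most $3W_j$ over the level. There are therefore at most $3\tau$ upward resets per level.

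Each downward reset at least halves $u_S$. Hence only $O(\log m)$ of them follow any one creation or upward reset. ∎

## 5. Small representatives of real costs

We want to subtract a tension from the costs so that $\|c^p\|$ stays within a constant factor of $N_G(p)$. There are two obstacles: $p$ is unknown, and a single deletion can reduce $N_G(p)$ by an arbitrarily large factor. Lemma 7 sets aside a few edges, after which only a polynomial range of scales matters. Lemma 8 handles that range.

A *spanner* of a family of at most $M$ vectors in $\mathbb R^2$ is a subfamily of at most two vectors such that every member is a linear combination of them, with coefficients of total absolute value at most $2M$. This is a weak form of the barycentric spanners of [14].

A spanner can be maintained in $O(\log M)$ time per deletion, as follows. Place the vectors at the leaves of a balanced binary tree. At each node, choose from the at most four vectors stored at its children a basis of their span with maximum area (maximum length if the span is a line). By Cramer's rule, each level multiplies the coefficient bound by at most two.

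For fixed $p$, let $\theta_k(G)$ be the least $\theta\ge0$ such that some $x\equiv c^p$ has $|x_e|\le\theta$ on all but at most $k$ edges. Capacities play no role in this definition.

**Lemma 7.** There is a bound $P=\mathrm{poly}$ with the following property. Given $G$ and $k$, but not $p$, we can compute in time $M\phi^{-3}m^{o(1)}$ a set $U$ of at most $k\phi^{-2}m^{o(1)}$ edges such that, for each fixed $p$, w.h.p.
$$\theta_0(G-U)\le P\,\theta_k(G).$$

*Proof.* For $k=0$ take $U=\emptyset$. Otherwise let $\theta=\theta_k(G)$. For the analysis, fix $z$ and a set $B$ of at most $k$ edges such that $|c^p+\nabla z|\le\theta$ outside $B$.

Apply Lemma 5 with unit capacities, singleton $\mathcal P$, $t=0$ and $W=|E(G)|$. Call the parts of $\mathcal Q$ clusters.

**Step 1: make the costs inside clusters small.** Every cluster with at least two vertices induces a graph of conductance at least $\phi/\chi$. Consider its lazy random walk, with stationary distribution $\pi$. By Cheeger's inequality, for $T=O(\chi^2\phi^{-2}\log m)$, a $T$-step walk from any vertex ends at any given vertex $\rho$ with probability at least $\pi(\rho)/2$.

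In each such cluster choose a root $\rho\sim\pi$. For each vertex $v$ of the cluster, sample a $T$-step walk from $v$ conditioned to end at $\rho$. Dynamic programming does this in $\tilde O(TM)$ total time. Let $y(v)\in\mathbb R^2$ be the sum of the costs along the walk, signed by direction of traversal.

Call $v$ *spoiled* if its walk uses an edge of $B$. Averaged over $\rho$, this is at most twice as likely as for an unconditioned walk from $v$. A stationary step traverses a given edge with probability $1/\mathrm{vol}$, where $\mathrm{vol}$ is the internal volume of the cluster. So the expected total internal degree of all spoiled vertices is at most $2Tk$.

An unspoiled vertex satisfies $|y^p(v)-z(v)+z(\rho)|\le T\theta$. Thus, with probability at least $1/2$, all but at most $5Tk$ internal edges satisfy
$$|(c+\nabla y)^p_e|\le(2T+1)\theta. \tag{3}$$

Take the family of vectors $(c+\nabla y)_e$ over internal edges $e$. Remove a spanner of the remaining family $5Tk+1$ times, or until the family is exhausted. If the event above occurs and edges remain, then some removed spanner consists only of edges satisfying (3). All remaining internal edges then have $|(c+\nabla y)^p_e|\le\mathrm{poly}\cdot\theta$.

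Repeat this experiment independently $O(\log m)$ times on the same clusters, and let $U_1$ be the union of the removed edges. Then $|U_1|=O(Tk\log m)$, and w.h.p. some experiment succeeds.

Delete $U_1$ in the structure of Lemma 5. This refines the clusters. Choose a spanning tree of each new cluster, and choose $y':V\to\mathbb R^2$ so that $\tilde c=c+\nabla y'$ vanishes on these trees. On any other internal edge, $\tilde c$ equals the cost of its fundamental cycle. Cycle costs do not depend on potentials, so
$$|\tilde c^{\,p}_e|\le\mathrm{poly}\cdot\theta\quad\text{on all internal edges of }G-U_1. \tag{4}$$

**Step 2: contract.** Contract the clusters of $G-U_1$ and discard the internal edges. This gives a graph $G_1$ with costs $\tilde c$ and at most $\phi|E(G)|$ edges. We claim that
$$\theta_{(2\chi+1)k}(G_1)\le\mathrm{poly}\cdot\theta. \tag{5}$$

Removing $B$ divides each cluster $X$ into components. Call one with the largest $\deg_{\mathcal Q}$-weight the *main* component. By Lemma 5(b), every other component $Y$ satisfies $\deg_{\mathcal Q}(Y)\le\chi|E(Y,X\setminus Y)|$. All edges of $E(Y,X\setminus Y)$ belong to $B$. Therefore at most $2\chi k$ edges of $G_1$ have an endpoint outside the main components.

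On the edges of a main component that are not in $B$, (4) gives $|\nabla(z-y'^p)|\le\mathrm{poly}\cdot\theta$. So $z-y'^p$ is within $\mathrm{poly}\cdot\theta$ of a constant on that component. Use these constants as a potential on $G_1$. Every edge outside $B$ that joins two main components then has shifted cost at most $\mathrm{poly}\cdot\theta$ in absolute value. This proves (5).

**Step 3: recurse.** Apply the construction to $G_1$ with parameter $(2\chi+1)k$. After $O(1)$ levels no edges remain. Let $U$ be the union of all removed sets. Its size is $O(Tk\log m)(2\chi+1)^{O(1)}=k\phi^{-2}m^{o(1)}$.

By induction and (5), $\theta_0(G_1-U)\le\mathrm{poly}\cdot\theta$. Pull a potential witnessing this back to $G$, and add $y'^p$. Together with (4), this shows $\theta_0(G-U)\le\mathrm{poly}\cdot\theta$. ∎

**Lemma 8.** Let $H$, initially $H^0$, undergo edge deletions. Let its capacities lie in $[1,W]$, and let $W,P\le\mathrm{poly}$ be positive integers. In total time $Mm^{o(1)}$ we can maintain $y:V\to\mathbb R^2$, changing it only $O(\log m)$ times, so that for every $p$,
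$$\|(c+\nabla y)^p\|_H\le32N_H(p)+49\,\theta_0(H^0)/P .$$

*Proof.* Put $\theta=\theta_0(H^0)/P$.

**Reduction to integers.** First shift the costs to vanish on a spanning forest of $H^0$; this shift is added to $y$ at the end. Considering fundamental cycles gives $|c_e^p|\le MP\theta$ for all $e$.

Take a spanner $d_1,d_2$ of the costs, padded with zero vectors if necessary, and put $Q=M^2WP$. Write
$$c_e=(g_{e1}d_1+g_{e2}d_2)/Q,\qquad q(p)=(d_1^p,d_2^p)/Q,$$
with $\|g_e\|_\infty\le2MQ$. Then $c_e^p=\langle g_e,q(p)\rangle$ and $\|q(p)\|_\infty\le\theta/(MW)$.

Round each $g_e$ to a nearest integer vector $\bar g_e$. This changes $c^p$ by at most $\theta$ in the norm $\|\cdot\|_H$. Define a norm on $\mathbb R^2$ by
$$\mathcal N(q)=\|q\|_\infty+\min_z\sum_{e\in H}\lceil u_e\rceil\,\bigl|\langle\bar g_e,q\rangle+(\nabla z)_e\bigr| . \tag{6}$$
It never increases under deletions, and $\mathcal N(q(p))\le2N_H(p)+3\theta$.

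By linear programming duality, the minimum in (6) is the maximum cost of a circulation carrying at most $\lceil u_e\rceil$ in either direction on each edge $e$, with costs $\langle\bar g_e,q\rangle$. So for a polynomially bounded integer vector $q$, (B) detects when $\mathcal N(q)$ falls to a given integer threshold or below. It also computes a minimizing $z$.

**Maintaining a basis.** Choose an integer $\Theta\le\mathrm{poly}$ that bounds the initial norms of the two standard basis vectors. We maintain linearly independent integer vectors $q_1,q_2$ with $\mathcal N(q_i)\le\Theta$, starting with the standard basis. When $q_i$ is chosen, we compute a minimizer $z_i$ for it in (6).

Use (B) to monitor the vectors
$$4q_1+jq_2\quad\text{and}\quad jq_1+4q_2,\qquad j=-4,\dots,4 .$$
Whenever one of them has norm at most $\Theta$, substitute it for a basis vector whose coefficient in it is $4$, and restart the monitors. This multiplies $|\det(q_1,q_2)|$ by four. Since $\|q_i\|_\infty\le\Theta$, the determinant is at most $2\Theta^2$. So there are $O(\log m)$ substitutions.

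Suppose no substitution is possible, and consider $q=\alpha_1q_1+\alpha_2q_2$ with $\max_i|\alpha_i|=4$. Up to sign, $q$ differs from a monitored vector by at most half a basis vector. Hence $\mathcal N(q)\ge\Theta/2$. On the other hand, the potential $\alpha_1z_1+\alpha_2z_2$ makes the sum in (6) at most $8\Theta\le16\mathcal N(q)$. By homogeneity, the bound $16\mathcal N(q)$ holds for every $q$.

For $q=q(p)$ this potential is linear in $p$, so it equals $y^p$ for an explicit $y:V\to\mathbb R^2$. Undoing the rounding gives
$$\|(c+\nabla y)^p\|_H\le16\bigl(2N_H(p)+3\theta\bigr)+\theta. \qquad ∎$$

## 6. Maintaining a frame

**Lemma 9.** Let $G$ be a dynamic network with at most $M$ edges, where $m^{\Omega(1)}\le M\le\mathrm{poly}$, and let $0\le k\le M$. Divide time into *epochs*, starting a new one at every $(k+1)$-st edge update. We can maintain a network $G'$ with at most $\Gamma k$ edges such that:

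**(a)** Any frame of $G'$, together with explicitly maintained additional atoms, gives a frame of $G$. For fixed $p$, w.h.p. throughout an epoch, quality $\gamma'\ge1$ for $G'$ at $p$ gives quality $\Gamma\gamma'$ for $G$ at $p$.

**(b)** Apart from flow updates to $G$, an epoch costs at most $\Gamma M$ time and causes at most $\Gamma k$ edge updates and $\Gamma M$ flow updates to $G'$.

**(c)** A flow update to $G$ costs $O(\log m)$ time and causes $O(1)$ flow updates to $G'$.

*Proof.* **Construction.** Let $G^0$ be the network at the start of the epoch, without isolated vertices. Measure capacities in a unit that puts those of $G^0$ in $[1,\mathrm{poly}]$. Compute $U$ by Lemma 7, using fresh randomness.

Call the edges of $U$, and all edges inserted during the epoch, *special*. The other edges form a network $H$ on $V(G^0)$ that undergoes only deletions. Apply Lemma 8 to $H$ with the bound $P$ of Lemma 7. Set $y=0$ on new vertices and put $\hat c=c+\nabla y$.

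At most $k$ edges of $G^0$ are deleted during the epoch, and each surviving edge has capacity at least $1$. Hence $N_G(p)\ge\theta_k(G^0)$ throughout the epoch. Also $N_H(p)\le N_G(p)$. When Lemma 7 succeeds, Lemma 8 therefore gives
$$\|\hat c^{\,p}\|_H\le81\,N_G(p). \tag{7}$$
This holds whichever updates are made, so adaptivity causes no difficulty.

Maintain the hierarchy of Section 4 on $H$. Declare a vertex of $H$ a terminal as soon as it is an endpoint of a special edge. We may take $\tau=k\phi^{-2}m^{o(1)}$.

For each non-root node $S$, let $A_S$ equal $\nabla\mathbf 1_S$ on $H$ and zero on special edges. Maintain $f_S=\langle f,A_S\rangle$, and keep the boundary edges of $S$ in $H$ in a search tree with capacity sums. For unmarked $S$ put $u_S=\mu(S)$.

The sampler of $S$ returns $A_S(e)\mathbf 1_e$ with probability $u_e/u_S$ for each such boundary edge $e$, and returns zero otherwise. It is well defined because $u_S$ is at least the boundary capacity.

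The vertices of $G'$ are the marked nodes and the new vertices. Its edges are:

- each special edge $e$, with capacity $u_e$, flow $f_e$ and cost $\hat c_e$;
- for each marked non-root node $S$, an edge from $S^+$ to $S$, with capacity $u_S$, flow $f_S$ and cost zero.

These capacities lie in $[1/\mathrm{poly},\mathrm{poly}]$.

Define a linear map $\Lambda:\mathbb R^{E(G')}\to\mathbb R^{E(G)}$ that sends a special edge $e$ to $\mathbf 1_e$ and the edge $S^+S$ to $A_S$. It preserves inner products with the flow.

The map $\Lambda$ also sends tensions to tensions. Given $z'$ on $G'$, give each vertex of $H$ the value of the lowest marked node containing it, or zero if there is none. Keep the values of new vertices. The resulting $z$ satisfies $\nabla z=\Lambda\nabla z'$. On special edges this is immediate. On $H$ it follows by telescoping, since no edge of $H$ leaves a root.

The frame of $G$ has three kinds of atoms.

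1. For each edge $e$ of $H$: a cost atom with vector $\mathbf 1_e$, weight $u_e$ and cost $\hat c_e$. Its sampler returns $\mathbf 1_e$.
2. For each unmarked non-root node $S$ with $u_S>0$: a cut atom with vector $A_S$ and weight $u_S$.
3. Each atom of $G'$, with its vector mapped by $\Lambda$ and its type and stored numbers unchanged.

**The frame axioms.** An unmarked node touches no special edge, so its vector $A_S$ is a tension of $G$. Together with the property of $\Lambda$ just shown, this proves (F1).

In the sum in (F2), atoms of the first kind contribute $\hat c^{\,p}$ restricted to $H$. Up to a tension, atoms of the third kind contribute $\hat c^{\,p}$ restricted to the special edges. This proves (F2).

To sample an atom of the third kind, first sample in $G'$. If the result is a signed forest edge $S^+S$, run the sampler of $S$ and multiply the signs. By linearity of expectation this satisfies (F3).

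**Quality.** Let $r\equiv c^p$, and write $r=\hat c^{\,p}+\nabla z$. By (7),
$$\|\hat c^{\,p}\|_H\le81\|r\|_G,\qquad \|\nabla z\|_H\le82\|r\|_G .$$
Extend $z$ by Lemma 6(a), and put $\xi_S=z(S)-z(S^+)$. Then
$$\sum_Su_S|\xi_S|\le\phi^{-1}m^{o(1)}\|r\|_G .$$

Let $r'$ equal $r$ on special edges and $\xi_S$ on each edge $S^+S$ of $G'$. It differs from the $p$-costs of $G'$ by the tension $\nabla z$, and $\|r'\|_{G'}\le\phi^{-1}m^{o(1)}\|r\|_G$. Telescoping gives
$$r=\sum_{e\in H}\hat c^{\,p}_e\mathbf 1_e+\sum_{S\text{ unmarked}}\xi_SA_S+\Lambda r' ,$$
where nodes with $u_S=0$ have $A_S=0$. Expand $r'$ by (1) in the frame of $G'$. The result is a representation of $r$ of the form (1), with total weight at most $\Gamma\gamma'\|r\|_G$. This proves (a).

**Updates.** Lemmas 5, 7 and 8 take $M\phi^{-3}m^{o(1)}$ time per epoch. Maintaining the boundary lists, the values $f_S$ and the additional atoms takes $\tilde O(M)$ operations.

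The marked forest has $O(\tau)$ edges and undergoes $O(\tau\log m)$ edge updates, by Lemma 6(b). Each of the $O(\log m)$ changes of $y$ is handled by deleting and reinserting the at most $|U|+k$ special edges of $G'$. At the end of the epoch we delete all edges of $G'$. This proves (b) and the size bound. For $k=0$, there are no special edges or terminals, and $G'$ is empty.

Finally, an edge lies on the boundary of at most $2h=O(1)$ nodes, which proves (c). ∎

*Proof of Proposition 3.* Apply Lemma 9 successively at levels $i=0,\dots,D$, with
$$M_0=m,\qquad k_i=\lfloor m^{1-(i+1)/D}\rfloor\ \ (i<D),\qquad k_D=0,\qquad M_{i+1}=\Gamma k_i .$$
The network produced by the last level is empty, and its empty frame has quality $1$. A union bound over the polynomially many epochs gives quality $\gamma=\Gamma^{D+1}=m^{O(1/D)}$ at the top level.

Since $k_i<m\le R$, induction shows that level $i$ receives at most $(2\Gamma)^iR$ edge updates and has at most $2(2\Gamma)^iR/(k_i+1)$ epochs. Moreover, $M_i/(k_i+1)\le\Gamma m^{1/D}$. So the epochs at level $i$ cost at most
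$$2(2\Gamma)^i\,\Gamma^2m^{1/D}R=R\,m^{O(1/D)}$$
time. The same expression bounds the number of flow updates they generate. Each flow update causes only $O(1)$ further ones over all deeper levels. A sampler passes through $O(1)$ levels and spends $O(\log m)$ time in each. ∎

## 7. Proofs of the theorems

Choose $D$ large enough in terms of $\varepsilon$. Repeating Proposition 4 independently $O(\log m)$ times and taking the majority value of $\beta$ makes it succeed w.h.p. Its time bound holds even if its hypothesis on $F$ is false.

*Proof of Theorem 2.* Assume the graph has a directed cycle. Let $b_e$ be the cost of $e$ and $-a_e$ its transit time. Then $F=(-\infty,\beta]$, where $\beta$ is the minimum ratio. Take a run of Proposition 4 that outputs the majority value and a subgraph containing a directed cycle. Any such cycle has weight zero at $\beta$, so it is optimal.

It remains to check bit lengths for rational input. Each of the $O(1)$ levels forms new costs only by taking sums and multiplying by rationals of $O(\log m)$ bits. Capacities and flows arise in the same way from the numbers $(1+\eta)^{-j}$ with $j\le J$. The walk probabilities in Lemma 7 involve polynomially many steps of a chain with small rational entries. The calls to (A) and (B) involve only polynomially bounded integers. All other numbers are obtained from these by constant-depth expressions in polynomial-length sums, binary products and quotients. So all bit lengths are polynomial. ∎

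*Proof of Theorem 1.* Use (C) to test whether the weight vector $a$ has a negative cycle.

- If it has none, set $\beta=+\infty$ and store $z_+$ with $a+\nabla z_+\ge0$.
- Otherwise $F$ is bounded above, and we run Proposition 4 to obtain $\beta$.

Symmetrically, replacing $\lambda$ by $-\lambda$, obtain either a finite $\alpha$, or $\alpha=-\infty$ and a potential $z_-$ with $-a+\nabla z_-\ge0$. If $F$ is nonempty, then w.h.p. its endpoints are $\alpha$ and $\beta$.

At each finite endpoint $\lambda_0$, use (C) to compute $z_{\lambda_0}$ with $w(\lambda_0)+\nabla z_{\lambda_0}\ge0$. If both endpoints are infinite, do this at $\lambda_0=0$. Declare $F$ empty if an endpoint computation fails or one of these calls reports a negative cycle. This always happens when $F$ is empty, and w.h.p. does not happen otherwise.

The advice consists of the endpoints and these $O(1)$ potentials. Given $\lambda\in F$, we interpolate as in [1]:

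- If $\alpha,\beta$ are finite and $\lambda=(1-t)\alpha+t\beta$ with $t\in[0,1]$, use $(1-t)z_\alpha+tz_\beta$.
- If $\beta=+\infty$ and $\lambda\ge\lambda_0$, use $z_{\lambda_0}+(\lambda-\lambda_0)z_+$.
- If $\alpha=-\infty$ and $\lambda\le\lambda_0$, use $z_{\lambda_0}+(\lambda_0-\lambda)z_-$.

In each case the shifted weights are a nonnegative combination of nonnegative vectors. Dijkstra's algorithm with Fibonacci heaps then finds the shortest paths in $O(m+n\log n)$ time. ∎
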